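# A Central Limit Theorem for the Dynamical Sine-Gordon Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a two-dimensional interface driven by a non-Gaussian noise with finite range of dependence and subject to a weak, possibly random, force that is periodic in the height. Throughout the subcritical regime $\beta^2<8\pi$, we show that the rescaled interface converges to the dynamical sine-Gordon model once a constant force is subtracted. In contrast with the Gaussian case, this subtraction can be necessary even for a pure sine as soon as $\beta^2>4\pi$. For $\beta^2\ge 8\pi$, every polynomially small coupling leads to the stochastic heat equation. All stochastic estimates follow by induction from a single averaging bound, without Feynman diagrams.

## 1 Introduction

Singular stochastic PDEs are expected to describe weakly nonlinear systems on large scales, whatever the law of the microscopic noise. For the KPZ and $\Phi^4_3$ equations this "weak universality" is well understood, including for non-Gaussian noise [HQ18, HS17, SX18]. For two-dimensional interfaces in a periodic potential, which model the roughening of crystal surfaces [CW78], the candidate limit is the dynamical sine-Gordon model
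$$\partial_t u=\tfrac12\Delta u+2\operatorname{Re}\big(\mathfrak a\,{:}e^{iu}{:}\big)+\beta\xi ,\tag{1.1}$$
where $\xi$ is space-time white noise and $\mathfrak a\in\mathbb C$.

Hairer and Shen [HS16] constructed local solutions to (1.1) for $\beta^2<16\pi/3$. They obtained them as limits of models with Gaussian noise and a trigonometric polynomial as nonlinearity. Chandra, Hairer and Shen [CHS18] reached all $\beta^2<8\pi$ for Gaussian noise and a pure sine, and Bringmann and Cao [BC24] proved global bounds for $\beta^2<6\pi$.

These works rest on the Coulomb gas formula for the moments of $e^{\pm i\Phi}$, where $\Phi$ solves the linear equation. That formula requires $\Phi$ to be Gaussian. The general bounds of [CH16] offer no substitute, as explained in [CHS18]. Nor does the usual central limit theorem for $\Phi$, since $e^{i\Phi}$ gets multiplied by a diverging constant. Non-Gaussian multiplicative chaos has been studied for real exponents [Jun20, BG25], but we know of no derivation of (1.1) from non-Gaussian noise, for any $\beta$.

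We give such a derivation for the models
$$\partial_t h=\tfrac12\Delta h+\lambda F(t,x,h)-c+\zeta(t,x),\qquad \lambda\ll1 .\tag{1.2}$$
It goes beyond [HS16, CHS18] in the following respects.

1. The noise $\zeta$ is a general local functional of Gaussian and Poisson noise, and every $\beta^2<8\pi$ is allowed. The periodic force $F$ may be random and correlated with $\zeta$, which covers height-dependent noise strengths.
2. Non-Gaussian noise creates a new divergence. For every $\beta^2\in(4\pi,8\pi)$, we exhibit a centred noise for which the model with $F=\sin$ and $c=0$ escapes to infinity on the relevant time scale.
3. For $\beta^2\ge8\pi$, the limit is Gaussian on every length scale that is a power of $1/\lambda$. For such couplings, this confirms the triviality anticipated in the introduction of [CHS18].

### 1.1 Structure of proof

We describe the nonlinearity at scale $\mu$ by a finite expansion in $\lambda$ and control the remainder deterministically. This part follows Duch's flow equation method [Duc21]. Flows for the static Gaussian model appear in [GM24, Mey26].

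The coefficients of the expansion are bounded by induction on their order. Each is split into a mean and a fluctuation, and the fluctuation is estimated through its sensitivity to the noise. This is the scheme of the spectral gap proofs of the BPHZ theorem [LOTT24, HSt24]. Three difficulties are specific to our problem.

1. Differentiating $e^{i\Phi}$ does not lower its degree, so the spectral gap inequality alone does not close the induction. We use its martingale form, in which the effect of resampling one box is first averaged over all later noise.
2. This averaging must produce decay. We show that averaging a local quantity of size one, scale $\mu$ and charge $Q\neq0$ over a time $R^2$ gains a factor $(\mu/R)^{\theta}$, for any $\theta<2$ with $\theta\le Q^2\beta^2/4\pi$. The proof uses the central limit theorem on one dyadic time slab at a time.
3. Neutral quantities do not decay in this way. They are however insensitive to constant shifts of $\Phi$, and by symmetry their means have no first-order response to linear shifts. This gives the gain $(\mu/R)^2$.

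### 1.2 Article Structure

Section 2 states the results. Section 3 contains the deterministic analysis, and Section 4 proves the averaging bound. Uniform bounds are obtained in Section 5 and convergence in Section 6. Section 7 shows that the counterterm can be necessary. Estimates on the linear equation are collected in the appendix.

### 1.3 Notation and Conventions

For $z=(t,x)\in\mathbb R^3$, set $|z|=|t|^{1/2}\vee|x_1|\vee|x_2|$ and $S_\mu z=(\mu^2t,\mu x)$. Closed balls are denoted by $B_\mu(z)$, and $B_\mu=B_\mu(0)$. Functions on $\mathbb R\times\mathbb T^2$, with $\mathbb T=\mathbb R/\mathbb Z$, are identified with periodic functions on $\mathbb R^3$.

We write $\mathcal L=\partial_t-\frac12\Delta$. Its fundamental solution is $G$, the periodisation of $G$ is $\bar G$, and the heat semigroup is $P_t$. The space $\mathcal C^{-\kappa}$ is the completion of $C^\infty(\mathbb T^2)$ under $\|f\|_{-\kappa}=\sup_{t\le1}t^{\kappa/2}\|P_tf\|_\infty$. The $L^p$ norm of a random variable is $\|\cdot\|_p$.

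For a test function $g(z_0,\dots,z_n)$, we abbreviate $g(z)=g(z,\dots,z)$ and $\int g=\int g(z)\,dz$. We set $\|g\|_{r,\mu}=\|g\circ S_\mu\|_{C^r}$, which increases with $\mu$. We write $\|g\|_{r,\mu;D}$ when all arguments of $g$ are restricted to $D$. For a distribution $X$ in $n+1\ge1$ variables, put
$$[X]_{r,\mu,z}=\mu^{-4}\sup\{|X(g)|:\ \|g\|_{r,\mu}\le1,\ g=0\text{ unless }z_0\in B_\mu(z)\}.$$
For $\mu\le\nu$, a partition of unity in $z_0$ gives
$$[X]_{r,\nu,z}\lesssim(\mu/\nu)^4\sum_{z'}[X]_{r,\mu,z'},\tag{1.3}$$
where $z'$ runs over a fixed set of $O((\nu/\mu)^4)$ points of $B_\nu(z)$.

A *word* is an element $q\in\mathbb Z^n$. Its *charge* is $Q=\sum q_j$, and $|q|=1+\sum|q_j|$. For a real function $w$, we set
$$e_w(z_0,\dots,z_n)=\exp\Big(i\sum_{j=1}^nq_jw(z_j)\Big),$$
the word being clear from the context. In any of the norms $\|\cdot\|_{r,\mu;D}$, and for any real constant $c$, the chain rule yields
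$$\|e_w\|\lesssim|q|^r(1+\|w-c\|)^r,\qquad \|e_w-e_{\bar w}\|\lesssim|q|^{r+1}\|w-\bar w\|(1+\|w\|+\|\bar w\|)^r.\tag{1.4}$$

## 2 Setting and Main Results

### 2.1 The Microscopic Model

Let $\omega$ consist of a white noise $\xi$ on $\mathbb R^3$ and an independent homogeneous Poisson point process with i.i.d. marks. Write $\tau_z\omega$ for $\omega$ seen from $z$. We consider real random fields
$$\zeta(z)=\bar\zeta(\tau_z\omega),\qquad F(z,h)=\bar F(\tau_z\omega,h)=\sum_{q\in\mathbb Z}F_q(z)e^{iqh}.$$

**Assumption 2.1.**

1. The functionals $\bar\zeta$ and $\bar F$ depend only on $\omega$ in $[-1,0]\times[-1,1]^2$. They are unchanged when $\omega$ is reflected by $x\mapsto-x$.
2. The fields $\zeta$ and $\partial_h^kF$, $k\ge0$, are continuous. The suprema of their absolute values over $z\in B_1$ and $h\in\mathbb R$ have moments of all orders.
3. One has $\mathbb E\zeta(0)=\mathbb EF_0(0)=0$ and $\beta^2:=\int\mathbb E[\zeta(0)\zeta(z)]\,dz>0$.

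Throughout, $\alpha=\beta^2/4\pi$.

For $\varepsilon\le1/10$, the same functionals define $\zeta$ and $F$ on $\mathbb R\times(\varepsilon^{-1}\mathbb T)^2$. Using these periodic fields, we set $\zeta^\varepsilon(z)=\varepsilon^{-2}\zeta(S_\varepsilon^{-1}z)$ and $F^\varepsilon(z,h)=F(S_\varepsilon^{-1}z,h)$. For $\lambda=\varepsilon^\gamma$, the rescaled height $u_\varepsilon=h\circ S_\varepsilon^{-1}$ from (1.2) solves
$$\mathcal Lu_\varepsilon=\varepsilon^{\gamma-2}F^\varepsilon(z,u_\varepsilon)-c_\varepsilon+\zeta^\varepsilon,\qquad u_\varepsilon(0)=u_0\in C(\mathbb T^2).\tag{2.1}$$
For fixed $\varepsilon$, this equation has a unique global mild solution and obeys the comparison principle.

### 2.2 Main Results

Let $\phi=G*(\mathbf 1_{t>0}\zeta)$ be the solution of the linear equation on the whole plane. For $\alpha<2$, the *amplitude* of the model is
$$\mathfrak a=\lim_{T\to\infty}T^{\alpha/2}\,\mathbb E\big[F_1(T,0)\,e^{i\phi(T,0)}\big].\tag{2.2}$$
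We prove in Lemma 6.1 that this limit exists.

Fix a smooth function $\varrho$ with integral one, even in $x$ and supported in a small part of $[0,1]\times[-1,1]^2$ near the origin. For $\zeta=\beta\varrho*\xi$, the variable $\phi(T,0)$ is Gaussian with variance $\alpha\log T+O(1)$. Every $\mathfrak a\in\mathbb C$ is therefore the amplitude of exactly one force $F(h)=\operatorname{Re}(Be^{ih})$, $B\in\mathbb C$. We call this pair, with $c_\varepsilon=0$, the *reference model*.

Up to an affine change of the unknown and the value of the coupling constant, this is the approximation that defines (1.1) in [HS16, CHS18]. By the solution to (1.1) we mean its limit in law. The existence of this limit is also part of our proof.

**Theorem 2.2.** *Let Assumption 2.1 hold, and let $\gamma>0$ satisfy $\gamma\ge2-\alpha$. There are real constants $c_\varepsilon$ such that, for all $u_0\in C(\mathbb T^2)$ and $T,\kappa>0$, the solution to (2.1) converges in law in $C([0,T],\mathcal C^{-\kappa})$ as $\varepsilon\to0$. The limit is as follows.*

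1. *If $\gamma=2-\alpha$, so that $\beta^2<8\pi$, it is the solution to (1.1) with $\mathfrak a$ given by (2.2).*
2. *If $\gamma>2-\alpha$, it is the solution to $\mathcal Lu=\beta\xi$. For $\beta^2\ge8\pi$ this covers every $\gamma>0$.*

**Remark 2.3.** Suppose that $F$ is deterministic and that $\zeta$ is a centred Poisson shot noise. Then $1-\cos s\le s^2/2$ gives $|\mathbb Ee^{i\phi}|\ge e^{-\operatorname{Var}\phi/2}$. Hence $\mathfrak a\ne0$ whenever $F_1\neq0$.

**Remark 2.4.** The coupling must be polynomially small. We make no claim for $\gamma=0$.

For Gaussian noise and a pure sine, no counterterm is needed. This fails for other noises.

**Theorem 2.5.** *Let $4\pi<\beta^2<8\pi$, $\gamma=2-\alpha$ and $F=\sin$. There are a noise satisfying Assumption 2.1 with this value of $\beta$ and a constant $c>0$ with the following property. If $u_\varepsilon$ solves (2.1) with $c_\varepsilon$ replaced by $0$, then for every $t>0$,*
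$$\mathbb P\Big(\int_{\mathbb T^2}u_\varepsilon(t,x)\,dx\ge c\,t\,\varepsilon^{2-2\alpha}\Big)\to1 .$$

This is an interface analogue of the transport that shot noise induces for a particle in a periodic potential [LBH95].

We now fix our exponents. In case 1 of Theorem 2.2, let $\gamma_0=\gamma$. In case 2, choose $\gamma_0\in(0,2)$ with $2-\alpha\le\gamma_0<\gamma$. Choose an irrational $\delta\in(2\gamma_0/3,\gamma_0)$ and set
$$\theta_0=2-\gamma_0,\qquad a_n=n\delta-2,\qquad\sigma=\delta/4,\qquad N=\lceil3/\sigma\rceil .$$
Then $\theta_0\in(0,2)$, $\theta_0\le\alpha$ and $a_n\neq0$. Moreover, $a_n+\theta_0>0$ for $n\ge2$.

## 3 The Effective Force

### 3.1 Definition

We solve $\mathcal L\Phi=\zeta^\varepsilon$ for all times by setting
$$\Phi(z)=\int_{\mathbb R\times\mathbb T^2}\big(\bar G(z-z')-\mathbf 1_{t'<-100}\big)\zeta^\varepsilon(z')\,dz' .$$
The integral converges by Lemma A.1. From now on, $\omega$ is described in the rescaled coordinates. Reflecting $\omega$ reflects $\Phi$, and translating $\omega$ translates $\Phi$ up to an additive random constant.

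Let $\chi$ be smooth, even in $x$, equal to one near $0$, and supported in $B_{1/N}$. Put
$$G_\mu=G\,\chi(S_\mu^{-1}\cdot),\qquad\dot G_\mu=\mu\partial_\mu G_\mu,\qquad\eta_\mu=\delta_0-\mathcal LG_\mu .$$
Then $\dot G_\mu=\mu^{-2}\dot G_1\circ S_\mu^{-1}$ and $\eta_\mu=\mu^{-4}\eta_1\circ S_\mu^{-1}$. Both $\dot G_1$ and $\eta_1$ are smooth and supported in $B_{1/N}$, and $\int\eta_1=1$.

Suppose that we are given constants $c_q$, indexed by words of length $2\le n\le N$. We assume that they vanish unless $Q=0$, satisfy $c_{-q}=\bar c_q$, and decay faster than any power of $|q|$. They will be chosen in Section 5, and $c_\varepsilon=\sum_qc_q$.

For $\mu\in[0,1]$, we define measures $X^q_\mu$ on $(\mathbb R^3)^{n+1}$. For $n=1$, set $\dot X^q_\mu=0$ and
$$X^q_\mu(g)=\varepsilon^{\gamma-2}\int F^\varepsilon_q(z)e^{iq\Phi(z)}g(z)\,dz .$$
For $2\le n\le N$, set recursively
$$X^q_\nu(g)=-c_q\int g+\int_0^\nu\dot X^q_\mu(g)\,\frac{d\mu}\mu ,\tag{3.1}$$
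$$\dot X^q_\mu(g)=\sum_{1\le j\le k<n}iq_j\iint g(z_0,\dots,z_n)\,\dot G_\mu(z_j-y)\,X^{q'}_\mu(dz_0\cdots dz_k)\,X^{q''}_\mu(dy\,dz_{k+1}\cdots dz_n),\tag{3.2}$$
where $q'=(q_1,\dots,q_k)$ and $q''=(q_{k+1},\dots,q_n)$.

Induction on $n$ shows that $X^q_\mu$ and $\dot X^q_\mu$ have the following properties.

* **(P1)** They are supported where $|z_j-z_0|\le(n-1)\mu/N$ for all $j$.
* **(P2)** Each has the form $e_\Phi A$, where the measure $A$ is covariant under translations and the reflection of $\omega$. The restriction of $A$ to $\{z_0\in D\}$ depends only on $\omega$ within distance $\mu+\varepsilon$ of $D$. Here we use that $e_\Phi=1$ on the diagonal when $Q=0$.
* **(P3)** For fixed $\varepsilon$ and $\omega$, each is Lebesgue measure in $z_0$ times a kernel whose mass is locally bounded and rapidly decreasing in $q$. For $\dot X_\mu^q$, this mass is $O(\mu^2)$.

By (P2), adding a constant to $\Phi$ multiplies these measures by a number of modulus one. The laws of $[X^q_\mu]_{r,\nu,z}$ and $[\dot X^q_\mu]_{r,\nu,z}$ therefore do not depend on $z$.

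For a real function $w$, define the functions $\mathcal E^n_\mu[w]$ and the *effective force* $\mathcal E_\mu[w]$ by
$$\int\varphi\,\mathcal E^n_\mu[w]\,dz=\sum_{q\in\mathbb Z^n}X^q_\mu\big(\varphi(z_0)e_w\big),\qquad\mathcal E_\mu=\sum_{n\le N}\mathcal E^n_\mu .$$
The derivative $D\mathcal E^n_\mu[w]h$ is obtained by inserting the factor $i\sum_jq_jh(z_j)$. With this notation, (3.2) gives
$$\mu\partial_\mu\mathcal E^n_\mu[w]=\sum_{k=1}^{n-1}D\mathcal E^k_\mu[w]\big(\dot G_\mu*\mathcal E^{n-k}_\mu[w]\big).\tag{3.3}$$
Moreover, $u_\varepsilon=\Phi+v$ solves (2.1) exactly when $\mathcal Lv=\mathcal E_0[v]$ and $v(0)=u_0-\Phi(0)$.

### 3.2 Stability of Solutions

Fix an integer $r\ge2$ and $0<\kappa\le\sigma/(r+1)$. In this subsection we drop $r$ from $[\,\cdot\,]_{r,\mu,z}$. Set
$$|\!|\!|X|\!|\!|_T=\sum_{n\le N}\sum_{q\in\mathbb Z^n}|q|^{r+2}\sup_{0<\mu\le1}\ \sup_{z\in[0,T]\times\mathbb R^2}\mu^{2-2n\sigma}[X^q_\mu]_{\mu,z},\qquad\|v\|_{(T)}=\sup_{t\le T}t^{\kappa/2}\|v(t)\|_\infty .$$

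**Lemma 3.1.** *Let $T\le1$ and $b\in\mathbb R$. Let $v$ be a continuous solution to $\mathcal Lv=\mathcal E_0[v]+b$ on $[0,T]\times\mathbb T^2$, and put $\mathcal Iv=v-P_tv(0)-bt$. If $|\!|\!|X|\!|\!|_T$, $\|v\|_{(T)}$ and $|b|T$ are at most $M$, then*
$$\|\mathcal Iv\|_\infty\le C_MT^{\sigma/4}.$$
*If $b=0$ and $(\bar X,\bar v)$ is a second such pair, possibly coming from another model, then*
$$\|\mathcal Iv-\mathcal I\bar v\|_\infty\le C_MT^{\sigma/4}\big(|\!|\!|X-\bar X|\!|\!|_T+\|v-\bar v\|_{(T)}\big).$$
*The constant $C_M$ does not depend on $\varepsilon$.*

*Proof.* Extend $v$ by zero outside $[0,T]$, and set
$$v_\mu=\eta_\mu*v,\qquad\mathcal R_\mu=\mathcal Lv-\mathcal E_\mu[v_\mu].$$
By (P3), $\mathcal R_\mu\to b$ locally uniformly in $(0,T)\times\mathbb T^2$ as $\mu\to0$. Since $\mu\partial_\mu v_\mu=-\dot G_\mu*\mathcal Lv$, identity (3.3) gives
$$\mu\partial_\mu\mathcal R_\mu=H_\mu+D\mathcal E_\mu[v_\mu](\dot G_\mu*\mathcal R_\mu),\qquad H_\mu=\sum_{\substack{k,l\le N\\k+l>N}}D\mathcal E^k_\mu[v_\mu]\big(\dot G_\mu*\mathcal E^l_\mu[v_\mu]\big).\tag{3.4}$$

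The bound on $\|v\|_{(T)}$ implies $\|v_\mu\|_{r,\mu}\lesssim\mu^{-\kappa}$. Using (1.4), (P1) and $(r+1)\kappa\le\sigma$, we obtain for $t\in[0,T]$ and any distribution $h$
$$\begin{gathered}{}[\mathcal Lv]_{\mu,z}\lesssim\mu^{-2-\kappa},\qquad\big[\mathcal E^n_\mu[v_\mu]\big]_{\mu,z}\lesssim\mu^{n\sigma-2},\\ \big[D\mathcal E^n_\mu[v_\mu](\dot G_\mu*h)\big]_{\mu,z}\lesssim\mu^{n\sigma}\sup_{z'\in B_{3\mu}(z)}[h]_{\mu,z'} .\end{gathered}\tag{3.5}$$

Let $d(z)=(t\wedge(T-t))^{1/2}$ and
$$\Upsilon(\nu)=\sup_{z\in[0,T]\times\mathbb R^2}(d(z)+\nu)^{2+\kappa}[\mathcal R_\nu]_{\nu,z}.$$
By (3.5), the points with $d(z)<8\nu$ contribute $O(1)$. Together with (P3), this shows that $\Upsilon$ is bounded for fixed $\varepsilon$.

If $d(z)\ge8\nu$, then $d\ge d(z)/2$ on $B_{4\nu}(z)$. We integrate (3.4) and use (1.3), (3.5) and $N\sigma\ge3$ to get
$$[\mathcal R_\nu-b]_{\nu,z}\lesssim\int_0^\nu\big(\mu+\mu^\sigma d(z)^{-2-\kappa}\Upsilon(\mu)\big)\frac{d\mu}\mu .\tag{3.6}$$
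As $d(z)^2|b|\le M$, it follows that $\Upsilon(\nu)\lesssim1+\int_0^\nu\mu^{\sigma-1}\Upsilon(\mu)\,d\mu$. Gronwall's lemma gives $\Upsilon\lesssim1$.

Let $f=\mathbf 1_{[0,T]}\mathcal E_0[v]$. When $d(z)\ge8\nu$, we have $f=\mathcal E_\nu[v_\nu]+\mathcal R_\nu-b$ on $B_\nu(z)$. Then (3.5) and (3.6) yield
$$[f]_{\nu,z}\lesssim\nu^{\sigma/2-2}.\tag{3.7}$$

This bound extends to all $z\in\mathbb R^3$ and $\nu\le1$. Indeed, in the remaining cases $d\lesssim\nu$ on the part of $B_\nu(z)$ where $f\ne0$. Since $f$ is a bounded function, we may split the test function by a dyadic partition of unity in $(0,T)$. The piece on which $d\asymp\mu$ is covered by $O((\nu/\mu)^2)$ balls of radius comparable to $\mu$ for which (3.7) is known. It contributes $O(\nu^2\mu^{\sigma/2})$, and the sum over dyadic $\mu\lesssim\nu$ is $O(\nu^{2+\sigma/2})$, as required.

Now $\mathcal Iv=G*f$. On $[0,T]$, the kernel $G$ is the sum of $\int_0^{\sqrt T}\dot G_\mu\,d\mu/\mu$ and $T^{-1}\mathsf S\circ S_{\sqrt T}^{-1}$, for a fixed Schwartz function $\mathsf S$. Thus (3.7) proves the first claim.

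For the second claim, let $\Delta$ denote the sum in brackets in its statement. By (1.4), the differences between the barred and unbarred quantities in (3.5) obey the same bounds with an additional factor $\Delta$. The difference $\mathcal R_\mu-\bar{\mathcal R}_\mu$ solves (3.4) with $H_\mu$ replaced by
$$H_\mu-\bar H_\mu+\big(D\mathcal E_\mu[v_\mu]-D\bar{\mathcal E}_\mu[\bar v_\mu]\big)(\dot G_\mu*\bar{\mathcal R}_\mu).$$
In the region relevant for (3.6), this term has size $\Delta\,\mu^\sigma d(z)^{-2-\kappa}$ by the first part. The same argument therefore gives (3.7) for $f-\bar f$ with an additional factor $\Delta$. ∎

To reach arbitrary times, we combine the comparison principle with the symmetry $v\mapsto v+2\pi$. The relevance of this symmetry for long times is noted in [BC24].

**Proposition 3.2.** *Let $T,M>0$. Let $v$ and $\bar v$ be continuous solutions on $[0,T]$, with $b=0$, associated with $X$ and $\bar X$. If $|\!|\!|X|\!|\!|_T$, $|\!|\!|\bar X|\!|\!|_T$, $\|v(0)\|_{-\kappa}$ and $\|\bar v(0)\|_{-\kappa}$ are at most $M$, then*
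$$\|\mathcal Iv-\mathcal I\bar v\|_\infty\le C_{M,T}\big(|\!|\!|X-\bar X|\!|\!|_T+\|v(0)-\bar v(0)\|_{-\kappa}\big).$$

*Proof.* Choose $T_0\le1\wedge T$ with $C_{M+2}T_0^{\sigma/4}\le1$. The map $t\mapsto\|v\|_{(t)}$ is continuous and starts from $0$. For $t\le T_0$, Lemma 3.1 improves the bound $\|v\|_{(t)}\le M+2$ to $\|v\|_{(t)}\le M+1$. Hence $\|v\|_{(T_0)}\le M+1$.

The same argument shows that the solution $v^s$ started from $0$ at time $s$ satisfies $|v^s|\le1$ on $[s,(s+T_0)\wedge T]$. Each $v^s+2\pi j$, $j\in\mathbb Z$, is again a solution. By comparison,
$$\|v(t)\|_\infty\le\|v(s)\|_\infty+2\pi+1$$
on that interval. Consequently $(t\wedge1)^{\kappa/2}\|v(t)\|_\infty\le M'$ on $[0,T]$ for some $M'\ge M$ depending only on $M$ and $T$. The same holds for $\bar v$.

Now choose $T_1\le1\wedge T$ with $C_{M'}T_1^{\sigma/4}\le\frac12$. On $[0,T_1]$ we have
$$\|v-\bar v\|_{(T_1)}\le\|v(0)-\bar v(0)\|_{-\kappa}+\|\mathcal Iv-\mathcal I\bar v\|_\infty ,$$
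and the right-hand side also bounds $\|(v-\bar v)(T_1)\|_{-\kappa}$. The second part of Lemma 3.1 gives the claim on $[0,T_1]$. We then iterate over successive intervals of length $T_1$. ∎

## 4 Averages of Local Fields

Fix a word $q$ of length $n\le N$, an integer $r\ge2$ and a scale $\mu\in[\varepsilon,1]$. We abbreviate $|g|_R=\|g\|_{r,R;B_{3\mu}}$.

**Definition 4.1.** A *local field* at scale $\mu$ is a family
$$Y_z(g)=\int(g\,e_\Phi)(z+y_0,\dots,z+y_n)\,\mathsf a(\tau_z\omega;dy_0\cdots dy_n),\qquad z\in\mathbb R^3 .$$
Here $\mathsf a(\omega;\cdot)$ is a finite complex measure on $B_{2\mu}^{n+1}$ that depends only on $\omega$ in $B_{3\mu}$ and is reflected when $\omega$ is. The *size* of the field is $\mathcal N=\sup\{|Y_0(g)|:|g|_\mu\le1\}$. We also set
$$Y(g)=\int Y_z(g)\,dz,\qquad\bar m=\mathbf 1_{Q=0}\,\mathbb EY_0(1).$$

Fix $p\ge2$ and a local field with $\|\mathcal N\|_{2p}\le1$. Fix also an exponent $\theta$ such that
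$$0<\theta<2,\qquad\theta\le Q^2\alpha\ \text{ if }Q\neq0 .\tag{4.1}$$
In this section, implicit constants may grow polynomially in $|q|$. They do not otherwise depend on the field, nor on $\varepsilon$ or the scales. The letter $\Theta$ denotes a random variable, changing from line to line, each of whose moments is $\lesssim1$.

### 4.1 Conditional Expectations

Let $\mathcal F_s$ be generated by $\omega$ up to time $s$. Then $\zeta^\varepsilon$ is adapted, and its restriction to times after $s$ is independent of $\mathcal F_{s-\varepsilon^2}$.

For an interval $J$ that is bounded below, put $\Phi_J=G*(\mathbf 1_{t\in J}\,\zeta^\varepsilon)$. For $t>s\ge-100$, put $\Phi_{(-\infty,s]}(t)=P_{t-s}\Phi(s)$. This field is $\mathcal F_s$-measurable, and $\Phi=\Phi_{(-\infty,s]}+\Phi_{(s,\infty)}$ after time $s$.

For $10\mu\le R\le1$, let $Y^R$ be obtained from $Y_0$ by replacing $\Phi$ with $\Phi_{(-R^2,\infty)}$. Set $m_R=\mathbb EY^R(1)$.

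**Lemma 4.2.** *Let $w=\Phi_{(s,-R^2]}$ with $-\infty\le s\le-R^2$, and let $\mathcal G=\mathcal F_{-R^2-\varepsilon^2}$. For every $\mathcal G$-measurable test function $g$,*
$$\Big\|\mathbb E\big[Y^R(g\,e_w)-m_R\,g(0)\,e^{iQw(0)}\,\big|\,\mathcal G\big]\Big\|_p\lesssim(\mu/R)^2\,\big\||g|_R\big\|_{4p}.$$

*Proof.* We have $Y^R(h)=Y_0(he_{-W})$ with $W=\Phi_{(-\infty,-R^2]}$. Define $Y'$ like $Y^R$, but with $\Phi_{(-R^2+\varepsilon^2,\infty)}$. Lemma A.2 and (1.4) give, for all $h$,
$$|Y^R(h)|\le\mathcal N\Theta\,|h|_\mu,\qquad|(Y^R-Y')(h)|\le\mathcal N\Theta\,(\varepsilon/R)\,|h|_\mu .\tag{4.2}$$
The functional $Y^R$ is independent of $\mathcal G$, and $Y'$ is independent of $\mathcal F_{-R^2}$. Let $\mathsf M$ and $\mathsf M'$ be their means, viewed as deterministic linear functionals.

Take $h=ge_w$, which is $\mathcal F_{-R^2}$-measurable. Define $h^-$ in the same way after removing from $w$ the noise at times in $(-R^2-\varepsilon^2,-R^2]$. Then $h^-$ is $\mathcal G$-measurable, and Lemma A.2 gives
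$$|h|_R\le\Theta|g|_R,\qquad|h-h^-|_R\le\Theta(\varepsilon/R)|g|_R .$$
By independence, both $(Y^R-\mathsf M)(h^-)$ and $(Y'-\mathsf M')(h-h^-)$ have zero conditional mean given $\mathcal G$. Therefore
$$\mathbb E\big[(Y^R-\mathsf M)(h)\,\big|\,\mathcal G\big]=\mathbb E\big[(Y^R-Y'-\mathsf M+\mathsf M')(h-h^-)\,\big|\,\mathcal G\big].$$
By (4.2) and Hölder's inequality, this is $O\big((\varepsilon/R)^2\||g|_R\|_{4p}\big)$ in $L^p$.

It remains to evaluate $\mathsf M(h)$. Let $h_1$ be the part of the Taylor expansion of $h$ at $0$ that is linear in the spatial coordinates. Reflection symmetry gives $\mathsf M(h_1)=0$. Taylor's theorem gives $|h-h(0)-h_1|_\mu\lesssim(\mu/R)^2|h|_R$. Hence $|\mathsf M(h)-m_Rh(0)|\lesssim(\mu/R)^2|h|_R$, and $h(0)=g(0)e^{iQw(0)}$. ∎

For $s=-\infty$, one has $Y^R(ge_w)=Y_0(g)$. The proof works verbatim at any base point in $B_5$. It also works if all the $\sigma$-algebras are enlarged by variables independent of $\omega$.

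**Lemma 4.3.** *For $10\mu\le R\le1$, one has $|m_R-\bar m|\lesssim(\mu/R)^\theta$.*

*Proof.* For $Q=0$, take expectations in Lemma 4.2 with $g=1$ and $s=-\infty$.

For $Q\ne0$, let $R\le R'\le2R\wedge1$, and take $g=1$ and $s=-R'^2$. This gives
$$m_{R'}=m_R\,\mathbb Ee^{iQ\zeta^\varepsilon(f)}+O\big((\mu/R)^2\big),\qquad f(z)=\bar G(-z)\mathbf 1_{R^2\le-t<R'^2}.$$
The quantity $\|\bar G(t,\cdot)\|_{L^2}^2=\bar G(2t,0)$ exceeds $1/(4\pi t)$ by a bounded nonnegative amount. Hence
$$\tfrac12\beta^2\|f\|^2_{L^2}=\alpha\log(R'/R)+\vartheta,\qquad0\le\vartheta\lesssim R^2 .$$
Also $\|f\|_\infty\lesssim R^{-2}$, and $\|f-f(\cdot+y)\|_{L^2}^2\lesssim(\varepsilon/R)^2$ for $|y|\le2\varepsilon$. Since $|m_R|\lesssim1$ by (4.2), Lemma A.1 yields
$$m_{R'}=(R/R')^{Q^2\alpha}e^{-Q^2\vartheta}\,m_R+O\big((\mu/R)^2\big).\tag{4.3}$$
By (4.1), the quantity $(R/\mu)^\theta|m_R|$ increases by at most $O((\mu/R)^{2-\theta})$ when $R$ is doubled. It is bounded for $R\le20\mu$, and the increments are summable. ∎

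### 4.2 Fluctuations

Write $\Psi_R(t,x)=\big(P_{R^2}\Phi(t-R^2)\big)(x)$. The following estimate is the core of the proof.

**Proposition 4.4.** *Let $\mu\le\nu\le1$. Let $g$ be deterministic, with $\|g\|_{r,\nu}\le1$, and suppose that $g$ vanishes unless $z_0$ lies in a given ball of radius $3\nu$. Then*
$$\Big\|Y(g)-\bar m\int g\Big\|_p\lesssim\nu^4(\mu/\nu)^\theta .\tag{4.4}$$
*Moreover, for $10\mu\le R\le\nu$,*
$$\Big\|Y(g)-m_R\int g(z)e^{iQ\Psi_R(z)}dz\Big\|_p\lesssim\nu^4\Big(\frac\mu R\Big)^\theta\Big(\frac{R^2}{\nu^2}+\Big(\frac\mu R\Big)^{1\wedge(2-\theta)}\Big).\tag{4.5}$$

*Proof.* If $\nu<10\mu$, then (4.4) follows from the bound on $\mathcal N$. Otherwise it follows from (4.5) with $R=\nu$ and Lemma 4.3. It thus suffices to prove (4.5). Its left-hand side is unchanged when a constant is added to $\Phi$, so we may centre the ball at $0$. Only $z\in B_{5\nu}$ then contributes to $Y(g)$.

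*Step 1: the conditional mean.* Let $s(z)$ be the largest multiple of $\mu^2$ not exceeding $t-R^2-\varepsilon^2$. Put $E_z=\mathbb E[Y_z(g)|\mathcal F_{s(z)}]$. By Lemma 4.2,
$$E_z=m_R\,g(z)\,\mathbb E\big[e^{iQ\Psi_R(z)}\big|\mathcal F_{s(z)}\big]+O\big((\mu/R)^2\big)\quad\text{in }L^p .$$
If $Q=0$, the conditional expectation on the right can be dropped. If $Q\neq0$, dropping it costs $O(|m_R|\mu/R)=O((\mu/R)^{1+\theta})$, by Lemmas A.2 and 4.3. It remains to show that
$$\Big\|\int(Y_z(g)-E_z)\,dz\Big\|_p\lesssim\nu^2\mu^\theta R^{2-\theta}.\tag{4.6}$$

*Step 2: resampling.* Partition $\mathbb R\times\mathbb T^2$ into boxes $\Lambda$, each the product of an interval $(j\mu^2,(j+1)\mu^2]$ and a square of side $1/\lceil1/\mu\rceil$. Order the boxes by $j$, breaking ties arbitrarily. Let $\mathcal G_\Lambda$ be generated by $\omega$ in $\Lambda$ and in all earlier boxes.

A superscript $\Lambda$ indicates that $\omega$ has been resampled independently in $\Lambda$. The martingale increments of $Y_z(g)$ are
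$$\Delta_{\Lambda,z}=\mathbb E\big[Y_z(g)-Y^\Lambda_z(g)\,\big|\,\mathcal G_\Lambda\big],$$
and $Y_z(g)-E_z$ is their sum over the boxes lying after time $s(z)$.

Pick a point $z_\Lambda=(t_\Lambda,x_\Lambda)$ in each box. The nonzero terms in this sum satisfy $-10\mu^2\le t-t_\Lambda\le2R^2$. We claim that they obey
$$\|\Delta_{\Lambda,z}\|_p\lesssim K(z-z_\Lambda):=\Big(\frac\mu\ell\Big)^{2+\theta}\Big(1+\frac{|x-x_\Lambda|}\ell\Big)^{-3}\mathbf 1_{|t-t_\Lambda|\le2R^2},\tag{4.7}$$
where $\ell=\mu+|t-t_\Lambda|^{1/2}$ and distances are measured on the torus.

If $|z-z_\Lambda|\le20\mu$, then (4.7) follows from the bound on $\mathcal N$. Otherwise resampling does not affect $\mathsf a(\tau_z\omega;\cdot)$, so
$$Y_z(g)-Y^\Lambda_z(g)=Y_z(\tilde g),\qquad\tilde g=g\,(1-e_{w}),\qquad w=\Phi^\Lambda-\Phi .$$
The two noises agree outside $B_{2\mu}(z_\Lambda)$. Between that ball and $B_{3\mu}(z)$, a derivative of $\bar G$ of parabolic degree $k$ is bounded by a multiple of $\ell^{-2-k}(1+|x-x_\Lambda|/\ell)^{-3}$. We apply Lemma A.1 to each noise on $B_{2\mu}(z_\Lambda)$, and Sobolev embedding on $B_{3\mu}(z)$ to each derivative of $w$. With (1.4) and $\ell\lesssim\nu$, this gives
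$$\|\tilde g\|_{r,\ell;B_{3\mu}(z)}\le\Theta\,(\mu/\ell)^2\big(1+|x-x_\Lambda|/\ell\big)^{-3}.$$
This proves (4.7) when $t-t_\Lambda\le400\mu^2$, because then $\ell\lesssim\mu$.

If $t-t_\Lambda>400\mu^2$, put $R'^2=(t-t_\Lambda)/2$, so that $R'\asymp\ell$ and $10\mu\le R'\le1$. Enlarge $\mathcal F_{t-R'^2-\varepsilon^2}$ by the resampled noise. The resulting $\sigma$-algebra contains $\mathcal G_\Lambda$ and makes $\tilde g$ measurable. Jensen's inequality and Lemma 4.2 give
$$\|\Delta_{\Lambda,z}\|_p\lesssim|m_{R'}|\,\|\tilde g(z)\|_p+(\mu/\ell)^2\,\big\|\|\tilde g\|_{r,\ell;B_{3\mu}(z)}\big\|_{4p}.$$
If $Q=0$, then $\tilde g(z)=0$. If $Q\neq0$, then $|m_{R'}|\lesssim(\mu/\ell)^\theta$. In both cases (4.7) follows.

*Step 3: summation.* Since $\theta<2$,
$$\int K\lesssim\mu^{2+\theta}\int_0^{2R^2}(\mu+\sqrt t)^{-\theta}dt\lesssim\mu^{2+\theta}R^{2-\theta}.$$
Likewise, $\sum_\Lambda K(z-z_\Lambda)\lesssim\mu^{\theta-2}R^{2-\theta}$. By the inequalities of Burkholder and Minkowski, the square of the left-hand side of (4.6) is at most a constant times
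$$\sum_\Lambda\Big(\int_{B_{5\nu}}K(z-z_\Lambda)\,dz\Big)^2\lesssim\mu^{2+\theta}R^{2-\theta}\cdot\nu^4\mu^{\theta-2}R^{2-\theta}.$$
This proves (4.6). ∎

## 5 Uniform Bounds

Fix a smooth function $\psi$ with integral one, even in $x$ and supported in $B_1$. Set $\psi^\mu_z=\mu^{-4}\psi(S_\mu^{-1}(\cdot-z))$. For $n\ge2$, we choose recursively
$$\bar m^q_\mu=\mathbf 1_{Q=0}\,\mathbb E\dot X^q_\mu(\psi(z_0)),\qquad c_q=\mathbf 1_{a_n<0}\int_0^1\bar m^q_\mu\,\frac{d\mu}\mu .\tag{5.1}$$
This is legitimate because $\dot X^q$ involves only shorter words. By stationarity, $\psi$ may be replaced by any $\psi^\nu_z$. Induction shows that $X^{-q}$ is the complex conjugate of $X^q$, so that $c_{-q}=\bar c_q$.

We need one device to pass from a single test function to a supremum.

**Lemma 5.1.** *Given $n,r,\nu,z$, there are functions $g_k$, $k\in\mathbb Z^{3n+3}$, supported in $B_{3\nu}(z)^{n+1}$ and with $\|g_k\|_{r,\nu}\le1$, such that*
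$$[X]_{r+3n+4,\nu,z}\lesssim\nu^{-4}\sum_k(1+|k|)^{-3n-4}|X(g_k)|$$
*for every measure $X$ supported where all $|z_j-z_0|\le\nu$.*

*Proof.* Take a cutoff $\tilde\chi$ at scale $\nu$ that equals one on $B_{2\nu}(z)^{n+1}$ and is supported inside $B_{3\nu}(z)^{n+1}$. For the test functions $g$ in question, $X(g)=X(\tilde\chi^2g)$. Expand $\tilde\chi g$ in a Fourier series on the larger box. Its coefficients are $O((1+|k|)^{-r-3n-4})$. Let $g_k$ be a small multiple of $(1+|k|)^{-r}\tilde\chi$ times the $k$th Fourier mode. ∎

Define $r_0=1$ and $r_n=2r_{n-1}+3n+4$.

**Proposition 5.2.** *For all $n\le N$ and all $p,m\ge2$, one has*
$$\big\|[X^q_\mu]_{r_n,\mu,z}\big\|_p+\big\|[\dot X^q_\mu]_{r_n,\mu,z}\big\|_p\lesssim|q|^{-m}\mu^{a_n},\qquad|c_q|\lesssim|q|^{-m}\varepsilon^{a_n},$$
*uniformly in $q\in\mathbb Z^n$, $\mu\in(0,1]$, $z$ and $\varepsilon$.*

*Proof.* All bounds below hold in every $L^p$, with a factor $|q|^{-m}$ for every $m$. We suppress this factor, which absorbs the powers of $|q|$ from Section 4. We argue by induction on $n$, and prove in addition that
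$$[X^q_\mu]_{0,\mu,z}\lesssim\mu^{a_n}\wedge\varepsilon^{a_n}\qquad\text{for }\mu\le\varepsilon .\tag{5.2}$$

Let $n=1$. Then (5.2) follows from Assumption 2.1 and $\gamma>\delta$. The family
$$Y_z(g)=F_q^\varepsilon(z)e^{iq\Phi(z)}g(z)\tag{5.3}$$
is a local field at scale $\varepsilon$, with size $|F^\varepsilon_q(0)|$ and $\bar m=0$. For $\nu\ge\varepsilon$ and $g$ as in Proposition 4.4, the bound (4.4) with $\theta=\theta_0$ gives
$$\|X^q_\nu(g)\|_p\lesssim\nu^4\,\varepsilon^{\gamma-\gamma_0}\nu^{\gamma_0-2}\le\nu^{4+a_1}.\tag{5.4}$$
Lemma 5.1 concludes this case.

Let $n\ge2$. Apply the two measures in (3.2) one after the other. Since $\|\dot G_\mu\|_{r,\mu}\lesssim\mu^{-2}$, we find for every $r\ge0$
$$[\dot X^q_\mu]_{2r,\mu,z}\lesssim|q|\,\mu^2\sum_{k<n}\sum_{z'}[X^{q'}_\mu]_{r,\mu,z}\,[X^{q''}_\mu]_{r,\mu,z'},\tag{5.5}$$
where $z'$ runs over a bounded number of points. We have $a_k+a_{n-k}+2=a_n$ and $|q|\le|q'||q''|$. The induction hypothesis and Hölder's inequality therefore give $[\dot X^q_\mu]_{2r_{n-1},\mu,z}\lesssim\mu^{a_n}$.

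For $\mu\le\varepsilon$, we use (5.5) with $r=0$ together with (5.2). This gives
$$[\dot X^q_\mu]_{0,\mu,z}\lesssim\varepsilon^{a_n}(\mu/\varepsilon)^{b_n},$$
where $b_n=2$ if $a_n<0$ and $b_n=a_n$ otherwise.

Put $\bar\mu=\mu\vee\varepsilon$. By (P1) and (P2), $Y_z(g)=\dot X^q_\mu(\psi_z^{\bar\mu}(z_0)g)$ is a local field at scale $\bar\mu$, with $Y=\dot X^q_\mu$ and $\bar m=\bar m^q_\mu$. By the preceding bounds and (1.3), its size for $r=2r_{n-1}$ is at most of order
$$s_\mu=\bar\mu^{a_n}(\mu/\bar\mu)^{b_n}.$$
In particular, $|\bar m^q_\mu|\lesssim s_\mu$. Integrating in $\mu$ gives the bound on $c_q$, and then (5.2).

Finally, let $\nu\ge\varepsilon$. By (5.1), we can rewrite (3.1) as
$$X^q_\nu(g)=\int_0^\nu\Big(\dot X^q_\mu(g)-\bar m^q_\mu\int g\Big)\frac{d\mu}\mu+C_\nu\int g,\tag{5.6}$$
where $C_\nu=-\int_\nu^1\bar m^q_\mu\,d\mu/\mu$ if $a_n<0$, and $C_\nu=\int_0^\nu\bar m^q_\mu\,d\mu/\mu$ if $a_n>0$. In both cases $|C_\nu|\lesssim\nu^{a_n}$. By (4.4), the first term in (5.6) is bounded by a multiple of
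$$\nu^4\int_0^\nu s_\mu\,(\bar\mu/\nu)^{\theta_0}\,\frac{d\mu}\mu\lesssim\nu^{4+a_n},\tag{5.7}$$
because $a_n+\theta_0>0$. Lemma 5.1 completes the induction. ∎

From now on we take $r=r_N$ in Section 3.2.

**Corollary 5.3.** *For every $T$, all moments of $|\!|\!|X|\!|\!|_T$ are bounded uniformly in $\varepsilon$.*

*Proof.* Let $\mu_j=2^{-j}$ with $j\ge1$. By (1.3) and periodicity, there is a set $\Gamma_j$ of $O(2^{4j})$ points such that
$$\sup_{\mu\in[\mu_j,2\mu_j]}\ \sup_{z\in[0,T]\times\mathbb R^2}[X^q_\mu]_{r,\mu,z}\lesssim\max_{z\in\Gamma_j}\Big([X^q_{\mu_j}]_{r,\mu_j,z}+\int_{\mu_j}^{2\mu_j}[\dot X^q_\mu]_{r,\mu,z}\frac{d\mu}\mu\Big).\tag{5.8}$$
After multiplication by $\mu_j^{2-2n\sigma}$, this has $L^p$ norm $O(|q|^{-m}2^{4j/p}2^{-2jn\sigma})$. For large $p$ and $m$, we can sum over $j$ and $q$. ∎

## 6 Convergence

We first identify the amplitude.

**Lemma 6.1.** *Let $\alpha<2$, and let $m_R$ be associated with the field (5.3) for $q=1$. Then the limit (2.2) exists. For $R\in(0,1]$, the numbers $\mathfrak a_R=(R/\varepsilon)^\alpha m_R$ satisfy*
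$$\limsup_{\varepsilon\to0}|\mathfrak a_R-\mathfrak a|\lesssim R^2 .$$

*Proof.* The numbers $\mathfrak a_R$ are bounded, by Lemma 4.3 with $\theta=\alpha$. By (4.3), $|\mathfrak a_{R'}-\mathfrak a_R|\lesssim R^2+(\varepsilon/R)^{2-\alpha}$ for $R\le R'\le2R\wedge1$. Summing over scales gives
$$|\mathfrak a_R-\mathfrak a_{L\varepsilon}|\lesssim R^2+L^{\alpha-2},\qquad10\le L\le R/\varepsilon .\tag{6.1}$$

For fixed $L$, the number $\mathfrak a_{L\varepsilon}$ converges as $\varepsilon\to0$ to the expression in (2.2) at $T=L^2$. Indeed, cutting off the heat kernel at a large microscopic distance produces an error that is small uniformly in $\varepsilon$. After this cutoff, the periodic and planar expectations agree for small $\varepsilon$.

Taking $R=L'\varepsilon$ in (6.1) and letting $\varepsilon\to0$ shows that the expression in (2.2) is Cauchy. The last claim follows from (6.1) by letting first $\varepsilon\to0$ and then $L\to\infty$. ∎

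Now consider two models with the same $\beta$ and $\gamma$. If $\gamma=2-\alpha$, assume also that they have the same amplitude. Let $\varepsilon_k\to0$, and for each $k$ choose one of the two models. Denote the corresponding objects by $\Phi^k$, $X^k$ and $u^k$.

By Lemma A.3 and Skorokhod's theorem, we may assume that $\Phi^k\to\Phi^\infty$ almost surely in $C(\mathbb R,\mathcal C^{-\kappa})$, with the locally uniform topology. We extend this coupling to the underlying noises by using their conditional laws given $\Phi^k$.

**Proposition 6.2.** *For all $T$ and $p$, one has $|\!|\!|X^k-X^l|\!|\!|_T\to0$ in $L^p$ as $k,l\to\infty$.*

*Proof.* We show by induction on $n$ that $X^{q,k}_\nu(g)$ is Cauchy in every $L^p$, for fixed $q$, fixed $\nu$ and smooth $g$ as in Proposition 4.4. By Lemma 5.1 and dominated convergence, this implies $[X^{q,k}_\nu-X^{q,l}_\nu]_{r_n,\nu,z}\to0$ in every $L^p$.

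Let $n=1$. If $\gamma>2-\alpha$, the sequence tends to zero by (5.4). Suppose then that $\gamma=2-\alpha$. For $q\neq\pm1$, it again tends to zero, since (4.4) holds with some $\theta>\alpha$.

For $q=1$, we use (4.5) with $\theta=\alpha$ and Lemma 6.1. As $\Psi^k_R\to\Psi^\infty_R$ locally uniformly, they give
$$\limsup_{k\to\infty}\Big\|X^{1,k}_\nu(g)-\mathfrak a\,R^{-\alpha}\int g(z)e^{i\Psi^\infty_R(z)}dz\Big\|_p\lesssim R^{2-\alpha}.$$
Since $R$ can be taken arbitrarily small, the sequence is Cauchy. The case $q=-1$ follows by conjugation.

Let $n\ge2$. By the bilinear bound (5.5) and the induction hypothesis, $[\dot X^{q,k}_\mu-\dot X^{q,l}_\mu]_{r_n,\mu,z}\to0$ in $L^p$ for each $\mu>0$. In particular, $\bar m^{q,k}_\mu$ converges.

By the estimates leading to (5.7), the scales $\mu\le\mu_0$ contribute to (5.6) at most a multiple of a positive power of $\mu_0$, as soon as $\varepsilon_k\le\mu_0\le\nu$. The contribution of the other scales is Cauchy by dominated convergence. This completes the induction.

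Finally, apply (5.8) to $X^k-X^l$. The term indexed by $(q,j)$ tends to zero in $L^p$, and the proof of Corollary 5.3 provides a summable majorant. ∎

*Proof of Theorem 2.2.* We may assume that $\kappa\le\sigma/(r+1)$. With $c_\varepsilon=\sum_qc_q$ given by (5.1), we have
$$u^k=\Phi^k+P_t\big(u_0-\Phi^k(0)\big)+\mathcal Iv^k .$$
The first two terms converge almost surely in $C([0,T],\mathcal C^{-\kappa})$. The last is Cauchy in probability in the supremum norm, by Proposition 3.2, Corollary 5.3 and Proposition 6.2. Hence $u^k$ converges in law.

The sequence $\varepsilon_k$ and the choices of model were arbitrary. By interlacing sequences, we see that both models converge in law as $\varepsilon\to0$ and have the same limit.

In case 2, we take $(\zeta,0)$ as the second model. Its limit solves the stochastic heat equation by Lemma A.3.

In case 1, we take the reference model. We must check that (5.1) gives $c_\varepsilon=0$ for it. The measures $A^q$ in (P2) are then deterministic. Replacing $F$ by $F(\cdot+s)$ multiplies $A^q$ by $e^{iQs}$ and leaves every $c_q$ unchanged, so we may assume that $F$ is odd. Then $F_{-q}=-F_q$, and $\Phi$ has the same law as $-\Phi$. Induction in (3.1), (3.2) and (5.1) gives $A^{-q}=-A^q$ and $c_{-q}=-c_q$. Thus $c_\varepsilon=0$. ∎

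## 7 Divergence of the Counterterm

*Proof of Theorem 2.5.* Here $1<\alpha<2$, so that $a_2<0$. We first construct a noise for which the constants from (5.1) satisfy
$$\varepsilon^{2\alpha-2}c_\varepsilon\to c_*>0 .\tag{7.1}$$
Words of length at least three contribute $O(\varepsilon^{3\delta-2})=o(\varepsilon^{2-2\alpha})$ to $c_\varepsilon$, because $3\delta>2\gamma$. Computing the contributions of $(1,-1)$ and $(-1,1)$ gives
$$c_\varepsilon=-\tfrac12\varepsilon^{-2\alpha}\int G_1(z)\,\mathbb E\sin\big(\Phi(z)-\Phi(0)\big)\,dz+o(\varepsilon^{2-2\alpha}).$$

Let $\Pi$ be a Poisson process of unit intensity. Let $y$ be smooth, even in $x$, and supported in $[0,1]\times[-1,1]^2$. For $s\in\mathbb R$, we take, in microscopic coordinates,
$$\zeta=\beta\varrho*\xi+\mathcal LZ,\qquad Z(z)=s\sum_{z'\in\Pi}y(z-z').$$
The field $\mathcal LZ$ is centred and its covariance has integral zero. So Assumption 2.1 holds with the prescribed $\beta$.

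Up to a constant, $\Phi\circ S_\varepsilon$ is the sum of $Z$ and an independent centred Gaussian field. The variance of the increment of that Gaussian field between $0$ and $z$ converges, locally uniformly in $z$, to a finite limit $V(z)$. Indeed, noise older than $L^2$ contributes $O(L^{-2})$ to it, uniformly in $\varepsilon$, and the rest converges to its planar counterpart.

The function $\mathbb E\sin(Z(z)-Z(0))$ vanishes for $|z|>2$, where the two variables are independent and identically distributed. Therefore
$$\varepsilon^{2\alpha-2}c_\varepsilon\to c_*=-\tfrac12\int W(z)\,\mathbb E\sin\big(Z(z)-Z(0)\big)\,dz,\qquad W=Ge^{-V/2}.$$
The exponential formula for Poisson processes gives
$$\mathbb E\sin\big(Z(z)-Z(0)\big)=-\frac{s^3}6\int\big(y(z+z')-y(z')\big)^3dz'+O(s^4).$$
It follows that $c_*=\frac14s^3\mathcal J(y)+O(s^4)$, where
$$\mathcal J(y)=\iint\big(W(z-z')-W(z'-z)\big)\,y(z)\,y(z')^2\,dz\,dz' .$$

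Take nonzero admissible functions $y_1,y_2\ge0$, with $y_2$ supported at strictly later times than $y_1$. The coefficient of $a$ in the polynomial $\mathcal J(y_1+ay_2)$ is $\iint W(z-z')y_2(z)y_1(z')^2>0$. Hence $\mathcal J(y)\ne0$ for some $y$. A small $s$ of the appropriate sign then gives (7.1).

Without the counterterm, $v=u_\varepsilon-\Phi$ solves $\mathcal Lv=\mathcal E_0[v]+b$ with $b=c_\varepsilon\to\infty$. Work on the event $|\!|\!|X|\!|\!|_{t+1}\le M$. For large $M$, its probability is close to one uniformly in $\varepsilon$.

Let $\tau=8/b$, and apply Lemma 3.1 with the continuity argument from Proposition 3.2. For small $\varepsilon$, the solution started from $0$ at any time $t_0\le t$ stays within distance $1$ of $b(\cdot-t_0)$ on $[t_0,t_0+\tau]$. In particular, it ends above $2\pi$. Repeated comparison gives
$$v(t,x)\ge\min v(0,\cdot)+2\pi\lfloor t/\tau\rfloor-2\pi-1 .$$

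It remains to control the initial condition. We have
$$\|\Phi(0)\|_\infty\le\|P_{\varepsilon^2}\Phi(-\varepsilon^2)\|_\infty+\varepsilon^2\sup_{[-\varepsilon^2,0]\times\mathbb T^2}|\zeta^\varepsilon| .$$
By Lemma A.3 and Assumption 2.1, this is $O(\varepsilon^{-\kappa})$ in probability for every $\kappa>0$. The spatial mean of $\Phi(t)$ is bounded in probability. Both are negligible compared with $t/\tau\sim c_*t\,\varepsilon^{2-2\alpha}/8$, which proves the theorem. ∎

## Appendix A Estimates for the Linear Equation

The second bound below uses the classical argument of Stein and Tikhomirov [Tik80].

**Lemma A.1.** *For bounded real $f\in L^2(\mathbb R\times\mathbb T^2)$ and $p\ge2$, one has $\|\zeta^\varepsilon(f)\|_p\lesssim\|f\|_{L^2}$ and*
$$\Big|\mathbb Ee^{i\zeta^\varepsilon(f)}-e^{-\beta^2\|f\|_{L^2}^2/2}\Big|\lesssim\varepsilon^2\|f\|_\infty\|f\|^2_{L^2}+\sup_{|y|\le2\varepsilon}\|f-f(\cdot+y)\|^2_{L^2}.$$

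*Proof.* By approximation, we may assume that $f$ has compact support. Partition space-time into parabolic cells $C_k$ of size comparable to $\varepsilon$, and let $U_k=\zeta^\varepsilon(f\mathbf 1_{C_k})$. Then
$$\|U_k\|_p\lesssim\varepsilon^{-2}\|f\|_{L^1(C_k)}\lesssim\|f\|_{L^2(C_k)} .$$
The $U_k$ are centred and have a dependency graph of bounded degree. They therefore split into a bounded number of families of independent variables. Burkholder's inequality gives the first bound.

Let $U=\sum_kU_k$ and $\varphi(s)=\mathbb Ee^{isU}$ for $s\in[0,1]$. Let $U'_k$ and $U''_k$ be the sums of the variables within graph distance one and two of $k$. Then $U_k$ is independent of $U-U_k'$, and $(U_k,U'_k)$ is independent of $U-U''_k$. Taylor expansion gives
$$\mathbb E\big[U_ke^{isU}\big]=is\,\mathbb E[U_kU'_k]\,\varphi(s)+O\big(\|U_k\|_3^3+\|U_k'\|_3^3+\|U_k''\|_3^3\big).$$
Summing over $k$, we get $\varphi'(s)=-s\operatorname{Var}(U)\varphi(s)+O(\sum_k\|U_k\|_3^3)$. Hence
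$$\big|\varphi(1)-e^{-\operatorname{Var}(U)/2}\big|\lesssim\sum_k\|U_k\|_3^3\lesssim\varepsilon^2\|f\|_\infty\|f\|_{L^2}^2 .$$

The covariance $C^\varepsilon$ of $\zeta^\varepsilon$ is supported in $B_{2\varepsilon}$, is bounded in $L^1$, and has integral $\beta^2$. The claim now follows from
$$\operatorname{Var}(U)=\int C^\varepsilon(y)\Big(\|f\|_{L^2}^2-\tfrac12\|f-f(\cdot+y)\|_{L^2}^2\Big)dy .\qquad∎$$

**Lemma A.2.** *Let $R\le1$, and let $J\subset(-\infty,-R^2/2]$ be an interval as in Section 4.1. Then all moments of $\|\Phi_J-\Phi_J(0)\|_{r,R;B_{R/2}}$ are bounded uniformly in $R$, $J$ and $\varepsilon$. If $J\subset[-2R^2,-R^2/2]$ has length $\ell^2$, then $\|\Phi_J\|_{r,R;B_{R/2}}$ is $O(\ell/R)$ in every $L^p$.*

*Proof.* A derivative $\partial\bar G$ of parabolic degree $k$ satisfies $\|\partial\bar G(t,\cdot)\|_{L^2}^2\lesssim t^{-1-k}$. This holds for all $t>0$ if $k\ge1$, and for $t\le3$ if $k=0$. The time lag between $J$ and $B_{R/2}$ is at least $R^2/4$.

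By Lemma A.1, at each point of $B_{R/2}$ the corresponding derivative of $\Phi_J$ has $L^p$ norm $O(R^{-k})$ when $k\ge1$. For the short intervals, the bound is $O(\ell R^{-1-k})$ for all $k\ge0$. Sobolev embedding at scale $R$ gives the claims. ∎

**Lemma A.3.** *For every $\kappa>0$, the field $\Phi$ converges in law in $C(\mathbb R,\mathcal C^{-\kappa})$ as $\varepsilon\to0$. Its limit is given by the same formula with $\beta\xi$ in place of $\zeta^\varepsilon$.*

*Proof.* Any linear combination of pairings of $\Phi(t_j)$ with smooth functions has the form $\zeta^\varepsilon(f)$, with $f$ bounded and square integrable. The second bound of Lemma A.1 thus gives convergence of finite-dimensional distributions.

By the first bound, the $L^p$ norm of $\zeta^\varepsilon(f)$ is at most a constant times the standard deviation of $\xi(f)$. The usual Kolmogorov estimates for the two-dimensional stochastic heat equation therefore hold uniformly in $\varepsilon$, and they give tightness. ∎
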